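\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\CF}{\mathcal F}
\newcommand{\CX}{\mathcal X}
\newcommand{\CA}{\mathcal A}
\newcommand{\CP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\CL}{\mathcal L}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Re}{\operatorname{Re}}
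\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Horospherical foliations]{Cohomological equations for horospherical foliations in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the leafwise differential of the horospherical foliation of a compact negatively curved locally symmetric space has closed range in every degree, with Sobolev estimates for primitives. This extends the Flaminio--Forni solution of the cohomological equation from compact surfaces to all dimensions, and leads to a description of the leafwise cohomology for real hyperbolic manifolds.
\end{abstract}

\maketitle

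\tableofcontents

\section{Introduction}

A theorem of Flaminio and Forni \cite{FF} says that a smooth function on the unit tangent bundle of a compact hyperbolic surface is a smooth coboundary for the horocycle flow if and only if all invariant distributions vanish on it. In higher dimensions the horocycles are replaced by horospheres, and there is one cohomological equation for each degree of the leafwise de Rham complex. The corresponding problem is whether the leafwise cohomology is Hausdorff. We solve this problem for all compact locally symmetric spaces of negative curvature. The same cohomology underlies the interpretation of the Selberg trace formula as a Lefschetz formula for the geodesic flow, due to Guillemin, Patterson and Juhl \cite{Gu, Pa, Ju}.

\subsection{Leafwise cohomology}
Let $G$ be a connected linear simple Lie group of real rank one, with an Iwasawa decomposition $G=KAN$. Let $M$ be the centralizer of $A$ in $K$. Lie algebras are denoted by gothic letters. Choose $H\in\fa$ so that the eigenspace decomposition of $\ad H$ reads
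\[
\g=\bigoplus_{j=-\kappa}^{\kappa}\g_j,\qquad \g_0=\m\oplus\R H,\qquad \n=\bigoplus_{j>0}\g_j,
\]
with $\g_1\neq\{0\}$ and $\g_\kappa\neq\{0\}$. Thus
\[
\kappa=\begin{cases}1, &\text{if $G/K$ is a real hyperbolic space;}\\ 2,&\text{otherwise.}\end{cases}
\]
Put
\[
a_t:=\exp(tH),\qquad n:=\dim\n,\qquad \rho:=\tfrac12\operatorname{tr}(\ad H|_\n)\in\tfrac12\Z .
\]

Let $\Gamma\subset G$ be a torsion-free cocompact lattice. The manifold $\CX:=\Gamma\backslash G/K$ has dimension $n+1$, and its unit tangent bundle is $T^1\CX=\Gamma\backslash G/M$. Right translation by $a_t$ is the geodesic flow. The $N$-orbits project to the leaves of the stable horospherical foliation $\CF$ of $T^1\CX$.

A finite-dimensional unitary representation $\tau$ of $M$ gives a vector bundle on $T^1\CX$ that is flat along $\CF$. The smooth leafwise $p$-forms with values in this bundle make up the Fr\'echet space
\begin{equation}\label{forms}
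\CA^p(\CF,\tau):=\left(\wedge^p\n^*\otimes\tau\otimes C^\infty(\Gamma\backslash G)\right)^M ,
\end{equation}
and the leafwise differential $\rd$ is the Chevalley--Eilenberg differential of $\n$. Write $\oH^p(\CF,\tau)$ for the cohomology of this complex, with the quotient topology. We omit $\tau$ when it is trivial. For an integer $s\geq0$, let $\norm{\,\cdot\,}_s$ be the $L^2$ Sobolev norm of order $s$.

The decomposition of $L^2(\Gamma\backslash G)$ into irreducible representations splits \eqref{forms} into infinitely many subcomplexes. Each of them is known to have finite-dimensional cohomology. This does not imply that $\rd$ has closed range, since primitives chosen in the separate summands need not add up to a smooth form. Linear foliations of the torus with Liouville slope show that such a failure can occur.

\subsection{Cohomological equations}
Our main theorem says that it does not occur for $\CF$.

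\begin{thm}\label{thm:main}
Let $1\leq p\leq n$. Then $\rd\CA^{p-1}(\CF,\tau)$ is closed in $\CA^p(\CF,\tau)$, and hence $\oH^p(\CF,\tau)$ is Hausdorff.

Moreover, there is an integer $b$, depending only on $G$, with the following property. For every integer $s\geq0$ there is a constant $C=C(\Gamma,\tau,s)$ such that every $\omega\in\rd\CA^{p-1}(\CF,\tau)$ has a primitive $u\in\CA^{p-1}(\CF,\tau)$ with
\begin{equation}\label{mainest}
\norm{u}_s\leq C\,\norm{\omega}_{\kappa s+b}.
\end{equation}
\end{thm}

For real hyperbolic manifolds the loss of derivatives in \eqref{mainest} is thus independent of $s$.

Suppose that $p=n$ and $\tau$ is trivial. Then $\rd$ is the leafwise divergence $\operatorname{div}_\CF$, which maps vector fields tangent to $\CF$ to functions. Call a distribution on $T^1\CX$ \emph{invariant} if it vanishes on the divergences of all smooth vector fields tangent to $\CF$. Equivalently, its lift to $\Gamma\backslash G$ is $N$-invariant. Write $W^s$ for the Sobolev space of order $s$.

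\begin{cor}\label{cor:div}
If $f\in C^\infty(T^1\CX)$ is annihilated by all invariant distributions, then the equation
\begin{equation}\label{diveq}
\operatorname{div}_\CF u=f
\end{equation}
has a smooth solution. If $f\in W^{\kappa s+b}$ is annihilated by all invariant distributions in $W^{-\kappa s-b}$, then \eqref{diveq} has a solution in $W^s$ with $\norm{u}_s\leq 2C\norm{f}_{\kappa s+b}$.
\end{cor}

For real hyperbolic manifolds we also describe the cohomology. Denote by $\CL$ the Lie derivative along the geodesic flow, which acts on $\oH^p(\CF)$. Denote by $\Delta\geq0$ the Laplacian on functions on $\CX$, for the metric of curvature $-1$. Let $F_k$ be the representation of $\SO_0(n+1,1)$ on the harmonic homogeneous polynomials of degree $k$ on $\R^{n+1,1}$.

\begin{thm}\label{thm:hyp}
Suppose that $G=\SO_0(n+1,1)$ with $n\geq2$. For $0\leq p\leq n$ and $\beta\in\C$, the $\beta$-eigenspace of $\CL$ in $\oH^p(\CF)$ has dimension
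\[
\begin{cases}
\dim\oH^p(\Gamma,F_k),&\text{if $\beta=k\in\Z_{\geq0}$;}\\
\dim\ker\left(\Delta+\beta(\beta+n)\right),&\text{if $\beta\notin\Z_{\geq0}$ and $p=n$;}\\
0,&\text{otherwise.}
\end{cases}
\]
For $p<n$ these eigenspaces span a dense subspace. In particular, for $0<p<n$, all closed leafwise $p$-forms are exact if and only if $\oH^p(\Gamma,F_k)=\{0\}$ for all $k\geq0$.
\end{thm}

To each irreducible summand of $L^2(\Gamma\backslash G)$ we attach an exponent $\lambda$, real or purely imaginary, such that $\lambda^2-(\CL+\rho)^2$ is null-homotopic on the corresponding subcomplex. Theorem \ref{thm:main} rests on three estimates whose constants do not depend on the summand.
\begin{itemize}
\item When $\lambda$ is imaginary, we invert this operator after averaging along the leaves (Proposition \ref{prp:imag}). The averaged resolvent of the flow may have poles at $\pm\lambda$, but only in the top degree. A primitive never has top degree, so these poles play no role.
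\item When $\lambda$ is real and large, we control only the Sobolev norms of order up to about $\lambda/\kappa$ (Proposition \ref{prp:real}). This is enough, and for this reason no Diophantine condition on the spectrum is needed.
\item Infinitely many summands may have bounded exponent. For all but finitely many of them, the centre of the enveloping algebra provides a contracting homotopy (Proposition \ref{prp:nonres}).
\end{itemize}
For each $s$ only finitely many summands remain, and these are treated one at a time (Proposition \ref{prp:single}).

We turn to the history of the problem. For surfaces, Guillemin \cite{Gu} studied the leafwise cohomology one representation at a time. Flaminio and Forni \cite{FF} proved Sobolev estimates that are uniform over the spectrum, by computing in explicit bases of the unitary representations of $\mathrm{PSL}_2(\R)$. For $n=1$ their result is sharper than Corollary \ref{cor:div}: the loss is $1+\varepsilon$ derivatives, and the surface need not be compact.

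For $n\geq2$, the cohomology of the separate summands and its relation to Selberg zeta functions were studied in depth by Juhl \cite{Ju} and by Bunke and Olbrich \cite{BO1, BO2}. As far as we know, the closedness of the range on $T^1\CX$ has remained open, apart from the low-dimensional results recalled here. The nearest results are the following.
\begin{itemize}
\item For a single irreducible representation, closedness follows from Casselman's comparison theorem. See \cite{BO2} for rank one, \cite{HT} for minimal parabolic subgroups, and \cite{XY} for all parabolic subgroups. These theorems give no control of the constants as the representation varies.
\item Mieczkowski \cite{Mi} studied the first cohomology of unipotent $\R^2$-actions on quotients of $\SL_2(\R)\times\SL_2(\R)$ and $\SL_2(\C)$. Ram\'irez \cite{Ra} treated higher degrees for products of copies of $\mathrm{PSL}_2(\R)$.
\item For the weak stable foliation of a hyperbolic surface, the cohomology was computed by Maruhashi and Tsutaya \cite{MT}. The finiteness theorem of \cite{BO2} for the cohomology of $\Gamma$ with coefficients in a principal series is a statement about one value of the spectral parameter of the flow, whereas $\CF$ involves all values at once.
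\item For a single representation, the dimension count behind Theorem \ref{thm:hyp} is essentially known \cite{BO1, Ju}. The new point is that it accounts for the whole of $\oH^p(\CF)$.
\end{itemize}

\begin{rmk}
We do not claim that $b$, or the factor $\kappa$ in \eqref{mainest}, is optimal. The constant $C$ depends on $\tau$. Hence, for $n\geq2$, the theorem does not settle the analogous question for the action of $N$ on $\Gamma\backslash G$ itself, where all representations of $M$ occur together.
\end{rmk}

In Section \ref{sec:complex} we attach a complex to every unitary representation and construct two homotopies on it. Section \ref{sec:res} contains the analytic continuation of the averaged resolvent. The four estimates mentioned above are proved in Section \ref{sec:est}. We combine them in Section \ref{sec:proof} to obtain Theorem \ref{thm:main} and Corollary \ref{cor:div}. Theorem \ref{thm:hyp} is proved in Section \ref{sec:hyp}.

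\section{Leafwise complexes and their homotopies}\label{sec:complex}

In this section we fix notation and show that certain natural operators are null-homotopic. Since \eqref{forms} is additive in $\tau$, we assume from now on that $\tau$ is irreducible.

\subsection{Complexes attached to unitary representations}
Let $B$ be the multiple of the Killing form with $B(H,H)=1$, and let $\theta$ be the Cartan involution. The spaces $\g_j$ are orthogonal for the $K$-invariant inner product $-B(X,\theta Y)$. Fix an orthonormal basis $\mathcal B$ of $\g$ made of $H$ and of bases of $\m$ and of the spaces $\g_j$, $j\neq0$.

Let $(\pi,V)$ be a unitary representation of $G$. On its space $V^\infty$ of smooth vectors, put
\[
\norm{v}_s^2:=\sum_{i=0}^s\ \sum_{E_1,\dots,E_i\in\mathcal B}\norm{E_1\cdots E_iv}^2 .
\]
These Hilbert norms are $K$-invariant, and orthogonal subrepresentations are orthogonal for each of them. Define the complex
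\[
C^p(V):=\left(\wedge^p\n^*\otimes\tau\otimes V^\infty\right)^M ,
\]
with the tensor product norms, and write $\oH^p(V)$ for its cohomology. For $V=L^2(\Gamma\backslash G)$ we recover \eqref{forms} and its Sobolev norms, up to equivalence.

For a finite set $\Sigma$ of irreducible representations of $M$, let $V_\Sigma\subset V^\infty$ be the sum of the corresponding isotypic components. We have $\g V_\Sigma\subset V_{\Sigma'}$ for a finite set $\Sigma'$ that depends only on $\Sigma$. The coordinates of the elements of $C^p(V)$ in a basis of $\wedge^p\n^*\otimes\tau$ lie in $V_\Sigma$, for a set $\Sigma$ that depends only on $\tau$.

The symbol $\lesssim$ denotes an inequality up to a constant that is \emph{independent of $V$}. The constant may depend on $G$, $\tau$, $s$ and on auxiliary data chosen independently of $V$. We write $\lesssim_V$ when it may also depend on $V$.

The element $H$ acts on $\wedge^p\n^*$ with eigenvalues $-w$, where the integers $w$, called the weights of degree $p$, satisfy
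\begin{equation}\label{weights}
0\leq w\leq2\rho,\qquad\text{and}\qquad w\leq2\rho-1\ \text{ if }p<n .
\end{equation}
The group $A$ acts diagonally on $\wedge^p\n^*\otimes V^\infty$, and hence on $C^\bullet(V)$ by chain maps. Let $\CL$ be the action of $H$, and put
\[
D:=\CL+\rho .
\]
On the component of weight $w$ we have $D=\pi(H)+\rho-w$ and $e^{tD}=e^{(\rho-w)t}\pi(a_t)$. Consequently
\begin{equation}\label{growth}
\norm{e^{tD}\omega}_s\leq e^{(\kappa s+\rho)\abs t}\,\norm{\omega}_s\qquad(t\in\R).
\end{equation}

Let $U(\g)$ be the complexified enveloping algebra and $\CZ(\g)$ its centre. Choose a basis $\{X_a\}$ of $\n$ with $X_a\in\g_{j_a}$, and let $Y_a\in\g_{-j_a}$ form the dual basis with respect to $B$. Since $\sum_a[X_a,Y_a]=2\rho H$, the Casimir element is
\begin{equation}\label{casimir}
\Omega=(H-\rho)^2-\rho^2+\Omega_M+2\sum_aX_aY_a ,
\end{equation}
where $\Omega_M$ is the Casimir element of $\m$. The eigenvalues of $\Omega_M$ on the irreducible representations of $M$ form a closed discrete set $\CC\subset[0,\infty)$. Let $c_\tau$ be the eigenvalue on $\tau$.

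\subsection{Two homotopies}
The first homotopy is the Casselman--Osborne lemma \cite{CO1} on the level of cochains.

\begin{lem}\label{lem:CO}
For every $Z\in\CZ(\g)$ there are a polynomial $P_Z$, of degree at most the order of $Z$, and an $M$-invariant element $\delta_Z\in\End(\wedge^\bullet\n^*)\otimes U(\g)$ of degree $-1$, such that
\[
Z-P_Z(D)=\rd\delta_Z+\delta_Z\rd
\]
on $C^\bullet(V)$ for every $V$. The element $\delta_Z$ does not depend on $\tau$, and
\[
P_\Omega(x)=x^2-\rho^2+c_\tau.
\]
\end{lem}

\begin{proof}
The Harish-Chandra projection gives elements $Z_i\in\CZ(\m)$ with
\begin{equation}\label{HC}
Z-\sum_iZ_i(H-\rho)^i\in\n U(\g).
\end{equation}
Consider the cochain complex $\wedge^\bullet\n^*\otimes U(\g)$, where $\g$ acts on $U(\g)$ by left multiplication. It consists of free right $U(\g)$-modules. As $U(\g)$ is free over $U(\n)$, its cohomology is concentrated in degree $n$. It is therefore a free resolution of $\wedge^n\n^*\otimes U(\g)/\n U(\g)$.

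Let $\m$ and $\fa$ act diagonally on this complex, and define $D$ as before. Then $Z-\sum_iZ_iD^i$ is a right $U(\g)$-linear chain map. In degree $n$ it is left multiplication by the element \eqref{HC}, so it induces zero on cohomology. Hence it equals $\rd\delta_Z+\delta_Z\rd$ for a right $U(\g)$-linear map $\delta_Z$. This is an identity in the algebra $\End(\wedge^\bullet\n^*)\otimes U(\g)$, and so it holds with coefficients in any $\g$-module.

If $n=1$, then $\m=\{0\}$. If $n\geq2$, then $M$ is connected, because the sphere $K/M$ is simply connected. In both cases the $Z_i$ are $M$-invariant, and we may average $\delta_Z$ over $M$. On $C^\bullet(V)$ each $Z_i$ acts by the scalar by which it acts on the dual of $\tau$. This defines $P_Z$. The formula for $P_\Omega$ follows from \eqref{casimir}.
\end{proof}

Put $\delta:=\delta_\Omega$, and let $b_0$ be its order as a differential operator. Suppose that $V$ is irreducible, with infinitesimal character $\chi_V$. The number $\chi_V(\Omega)$ is real. Define the \emph{exponent} $\lambda=\lambda_V\in\R_{\geq0}\cup\ri\R_{\geq0}$ by
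\[
\lambda^2=\chi_V(\Omega)+\rho^2-c_\tau .
\]
Then Lemma \ref{lem:CO} gives
\begin{equation}\label{box}
\lambda^2-D^2=\rd\delta+\delta\rd\qquad\text{on }C^\bullet(V).
\end{equation}

The second homotopy comes from averaging along the leaves. Fix $\varphi\in C_c^\infty(N)$ that has integral $1$ and is invariant under conjugation by $M$. For any unitary $V$, put
\[
S:=\int_N\varphi(x)\,\Theta(x)\,dx,\qquad\text{where}\quad\Theta(x):=\Ad^*(x)\otimes1\otimes\pi(x).
\]
This is a chain map of $C^\bullet(V)$.

\begin{lem}\label{lem:S}
There is an operator $h$ of degree $-1$ on $C^\bullet(V)$ such that
\[
1-S=\rd h+h\rd\qquad\text{and}\qquad\norm{h\omega}_s\lesssim\norm{\omega}_s\quad\text{for all }s .
\]
\end{lem}

\begin{proof}
By Cartan's formula, the derivative of $\Theta$ in the direction $X\in\n$ is $\rd\iota_X+\iota_X\rd$, where $\iota_X$ is the contraction. Hence
\[
h:=-\int_\n\varphi(\exp X)\int_0^1\Theta(\exp tX)\,\iota_X\,dt\,dX
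\]
satisfies the identity. It commutes with $M$ by the invariance of $\varphi$. The estimate holds because $\norm{\pi(g)v}_s\lesssim\norm v_s$ for $g$ in a compact set.
\end{proof}

\section{Averaged resolvents}\label{sec:res}

In this section $V$ is irreducible and unitary. We continue the resolvent of the flow analytically after averaging it along $N$. The idea of deriving a differential equation for horospherical averages from the Casimir element is due to Burger \cite{Bu}, and Edwards \cite{Ed} developed and iterated it for general groups. The identity \eqref{shift} below is a Laplace transform of that equation.

\subsection{Some identities}
For $\psi\in C_c^\infty(N)$, put $\pi(\psi):=\int_N\psi(x)\pi(x)\,dx$. For $X\in\n$, integration by parts gives $\pi(\psi)X=\pi(\psi^X)$ with $\psi^X\in C_c^\infty(N)$.

Let $\{E_i\}$ be the part of $\mathcal B$ that spans $\bigoplus_{j\leq0}\g_j$, and define $l_i\geq0$ by $E_i\in\g_{-l_i}$. For $Y\in\g$ we have $Y\pi(x)=\pi(x)\Ad(x^{-1})Y$. Expanding $\Ad(x^{-1})Y$ in the basis $\mathcal B$, we get
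\begin{equation}\label{commute}
Y\pi(\psi)=\pi(\psi')+\sum_i\pi(\psi_i)E_i ,
\end{equation}
where $\psi',\psi_i\in C_c^\infty(N)$ depend only on $\psi$ and $Y$. Since $E_i\pi(a_{-t})=e^{-l_it}\pi(a_{-t})E_i$, induction on $s$ yields
\[
\norm{\pi(\psi)\pi(a_{-t})v}_s\lesssim\norm v_s\qquad\text{uniformly for }t\geq0 .
\]
Therefore
\[
r_\psi(z)v:=\int_0^\infty e^{-zt}\,\pi(\psi)\pi(a_{-t})v\,dt\qquad(\Re z>0)
\]
is a holomorphic $V^\infty$-valued function of $z$, and
\begin{equation}\label{basic}
\norm{r_\psi(z)v}_s\lesssim(\Re z)^{-1}\norm v_s .
\end{equation}

\begin{lem}\label{lem:id}
For $\Re z>0$ we have
\begin{align}
r_\psi(z)X&=r_{\psi^X}(z+j)\qquad(X\in\g_j,\ j>0),\label{id1}\\
r_\psi(z)(H+z)&=\pi(\psi),\label{id2}\\
Yr_\psi(z)&=r_{\psi'}(z)+\sum_ir_{\psi_i}(z+l_i)E_i\qquad(Y\in\g).\label{id3}
\end{align}
If $v\in V^\infty$ satisfies $\Omega_Mv=cv$, then
\begin{equation}\label{shift}
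\begin{aligned}
&\left((z+\rho)^2-\lambda^2-c_\tau+c\right)r_\psi(z)v\\
&\qquad=-\pi(\psi)(H-z-2\rho)v-2\sum_ar_{\psi^{X_a}}(z+j_a)Y_av .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The relation $\pi(a_{-t})X=e^{-jt}X\pi(a_{-t})$ gives \eqref{id1}. Integrating the $t$-derivative of $e^{-zt}\pi(\psi)\pi(a_{-t})v$ gives \eqref{id2}, and \eqref{commute} gives \eqref{id3}. By \eqref{casimir},
\[
\left((H-\rho)^2-\lambda^2-c_\tau+c\right)v=-2\sum_aX_aY_av .
\]
Apply $r_\psi(z)$ to both sides. In view of
\[
(H-\rho)^2=(z+\rho)^2+(H+z)(H-z-2\rho),
\]
the identities \eqref{id1} and \eqref{id2} then give \eqref{shift}.
\end{proof}

\subsection{Analytic continuation}
Put
\[
\CP_V:=\{z\in\C\,:\,(z+\rho+j)^2=\lambda^2+c_\tau-c\ \text{ for some }j\in\Z_{\geq0},\ c\in\CC\}.
\]
When $z$ is bounded, the equation bounds both $j$ and $c$, because $c\geq0$. Thus $\CP_V$ is closed and discrete. Its complement is stable under $z\mapsto z+1$.

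\begin{prp}\label{prp:cont}
Let $\psi\in C_c^\infty(N)$, let $\Sigma$ be a finite set of irreducible representations of $M$, and let $v\in V_\Sigma$. Then $r_\psi(z)v$ extends holomorphically to $\C\setminus\CP_V$, and the identities of Lemma \ref{lem:id} remain valid on $V_\Sigma$. For all integers $s,m\geq0$ the following estimates hold.
\begin{itemize}
\item[(a)] Uniformly for $z$ in a compact subset of $\{\Re z>-m\}\setminus\CP_V$,
\[
\norm{r_\psi(z)v}_s\lesssim_V\norm v_{\max(s,m)} .
\]
\item[(b)] Fix a real number $x>-m$ with $x+\rho\geq1$. If $\lambda=\ri\nu$ with $\nu\geq1$, then $x\pm\lambda\notin\CP_V$, and
\[
\norm{r_\psi(x\pm\lambda)v}_s\lesssim\norm v_{s+m} .
\]
\end{itemize}
\end{prp}

\begin{proof}
All the inductions below are carried out for all $\psi$ and $\Sigma$ at once. The eigenspaces of $\Omega_M$ in $V_\Sigma$ are orthogonal for every Sobolev norm, and there are at most $\#\Sigma$ of them. So we may assume that $v$ is an eigenvector whenever we use \eqref{shift}.

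Since $j_a\geq1$, the identity \eqref{shift} extends $r_\psi(z)v$ from $\{\Re z>1-m\}\setminus\CP_V$ to $\{\Re z>-m\}\setminus\CP_V$. This gives the continuation. The identities persist because $\C\setminus\CP_V$ is connected.

(a) We use induction on $m$ and, for fixed $m$, induction on $s$. The case $m=0$ is \eqref{basic}. Let $m\geq1$. For $s=0$, the identity \eqref{shift} and the case $m-1$ give
\[
\norm{r_\psi(z)v}_0\lesssim_V\norm v_1+\sum_a\norm{Y_av}_{m-1}\lesssim\norm v_m .
\]
To pass from $s$ to $s+1$, it is enough to show that $\norm{Yr_\psi(z)v}_s\lesssim_V\norm v_{\max(s+1,m)}$ for $Y\in\mathcal B$. We examine the terms of \eqref{id3}.
\begin{itemize}
\item The term $r_{\psi'}(z)v$ is covered by the case $(s,m)$.
\item If $E_i=H$, then $r_{\psi_i}(z)Hv=\pi(\psi_i)v-z\,r_{\psi_i}(z)v$ by \eqref{id2}, and the case $(s,m)$ applies again.
\item If $E_i\in\m$, then $E_i$ is a bounded operator on $V_\Sigma$ for every Sobolev norm, since $M$ acts unitarily and $\Sigma$ is finite. The case $(s,m)$ applies once more.
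\item If $l_i\geq1$, then the case $(s,m-1)$ gives
\[
\norm{r_{\psi_i}(z+l_i)E_iv}_s\lesssim_V\norm{E_iv}_{\max(s,m-1)}\leq\norm v_{\max(s+1,m)} .
\]
\end{itemize}

(b) Let $z=x\pm\ri\nu$. For $j\geq0$ the imaginary part of $(z+\rho+j)^2$ is $\pm2\nu(x+\rho+j)$, while $\lambda^2+c_\tau-c$ is real. Hence $z\notin\CP_V$, and the scalar on the left of \eqref{shift} has absolute value at least $2\nu$. We argue by induction on $m$, the case $m=0$ being \eqref{basic}. For $m\geq1$ the induction hypothesis applies to $x+j_a$, and \eqref{shift} gives
\[
2\nu\,\norm{r_\psi(z)v}_s\lesssim\nu\norm v_s+\norm v_{s+1}+\sum_a\norm{Y_av}_{s+m-1} .
\]
As $\nu\geq1$, the estimate follows.
\end{proof}

\subsection{The resolvent on cochains}
For $\Re z>\rho$, define an operator on $C^p(V)$ by
\[
R(z):=\int_0^\infty e^{-zt}\,S\,e^{-tD}\,dt .
\]
Choose a basis of $\wedge^p\n^*\otimes\tau$ consisting of weight vectors. In this basis $R(z)$ is a matrix with entries of the form
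\begin{equation}\label{entries}
r_\psi(z+\rho-w),
\end{equation}
where $w$ is a weight of degree $p$ and the functions $\psi$ do not depend on $V$. By Proposition \ref{prp:cont}, $R(z)$ extends holomorphically, as an operator on $C^p(V)$, to all $z$ such that $z+\rho-w\notin\CP_V$ for every weight $w$ of degree $p$. The identities
\begin{equation}\label{Rid}
R(z)(z+D)=S\qquad\text{and}\qquad\rd R(z)=R(z)\rd
\end{equation}
are clear for $\Re z>\rho$. They therefore hold wherever both sides are defined.

\section{Estimates in irreducible representations}\label{sec:est}

In this section we construct primitives of exact cochains in four ways. As before, $V$ is irreducible and unitary, with exponent $\lambda$. Throughout,
\[
\omega=\rd v,\qquad v\in C^{p-1}(V),\qquad1\leq p\leq n,
\]
and a primitive of $\omega$ means an element $u\in C^{p-1}(V)$ with $\rd u=\omega$.

\subsection{Imaginary exponents}

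\begin{prp}\label{prp:imag}
If $\lambda^2\leq-1$, then $\omega$ has a primitive $u$ such that
\[
\norm u_s\lesssim\norm\omega_{s+\lceil\rho\rceil+b_0}\qquad\text{for all }s\geq0.
\]
\end{prp}

\begin{proof}
Let $w$ be a weight of degree less than $n$. By \eqref{weights}, the number $x=\rho-w$ satisfies $x+\rho\geq1$ and $x>-\lceil\rho\rceil$. By \eqref{entries} and Proposition \ref{prp:cont} (b), the operator
\[
Q:=\frac{R(\lambda)-R(-\lambda)}{2\lambda}
\]
is defined in all degrees less than $n$, and $\norm{Q\eta}_s\lesssim\norm\eta_{s+\lceil\rho\rceil}$ there. In these degrees, \eqref{Rid} gives
\[
R(\lambda)(\lambda^2-D^2)=S(\lambda-D),\qquad R(-\lambda)(\lambda^2-D^2)=-S(\lambda+D),
\]
so that $Q(\lambda^2-D^2)=S$. We apply this to $v$, whose degree is less than $n$. By \eqref{box},
\[
Sv=\rd Q\delta v+Q\delta\omega .
\]
Hence $S\omega=\rd Q\delta\omega$. By Lemma \ref{lem:S}, $u:=h\omega+Q\delta\omega$ has the required properties.
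\end{proof}

\subsection{Large real exponents}

\begin{prp}\label{prp:real}
If $\lambda$ is real and $\lambda\geq\rho+1$, then $\omega$ has a primitive $u$ such that
\[
\norm u_s\lesssim\norm\omega_{s+b_0}\qquad\text{for all $s\geq0$ with }\kappa s+\rho+1\leq\lambda .
\]
\end{prp}

\begin{proof}
We may assume that $\omega\neq0$. For $T>0$ define chain maps
\[
Q_T:=\int_{-T}^T\frac{\sinh\left(\lambda(T-\abs t)\right)}{2\lambda\cosh(\lambda T)}\,e^{tD}\,dt,\qquad J_T:=\frac{e^{TD}+e^{-TD}}{2\cosh(\lambda T)} .
\]
They preserve smoothness because $T$ is finite. Integrating by parts twice, we find that
\[
Q_T(\lambda^2-D^2)=1-J_T .
\]
Together with \eqref{box}, this shows that $u_T:=Q_T\delta\omega+J_Tv$ is a primitive of $\omega$.

Suppose that $\kappa s+\rho+1\leq\lambda$. The kernel in $Q_T$ is at most $e^{-\lambda\abs t}/(2\lambda)$. Hence \eqref{growth} gives
\[
\norm{Q_T\delta\omega}_s\leq\lambda^{-1}\norm{\delta\omega}_s\qquad\text{and}\qquad\norm{J_Tv}_s\leq2e^{-T}\norm v_s .
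\]
Only finitely many $s$ are involved. We may therefore choose $T$, depending on $v$, so that $\norm{J_Tv}_s\leq\norm\omega_0$ for all of them. Then $u:=u_T$ has the required properties.
\end{proof}

\subsection{Non-resonant infinitesimal characters}
Fix a finite set $\CZ_0$ of generators of $\CZ(\g)$. We call $V$ \emph{non-resonant} if there is $Z\in\CZ_0$ with
\begin{equation}\label{nonres}
\abs{\chi_V(Z)}\geq1+\max\left(\abs{P_Z(\lambda)},\abs{P_Z(-\lambda)}\right).
\end{equation}

\begin{prp}\label{prp:nonres}
There is an integer $b_1$, depending only on $G$, with the following property. If $V$ is non-resonant, then $\omega$ has a primitive $u$ such that
\[
\norm u_s\lesssim\norm\omega_{s+b_1}\qquad\text{for all }s\geq0.
\]
\end{prp}

\begin{proof}
Take $Z$ as in \eqref{nonres}, and put $f(x):=\chi_V(Z)-P_Z(x)$. The number $e:=f(\lambda)f(-\lambda)$ satisfies $\abs e\geq1$. Since $f(x)f(-x)$ is even, there is a polynomial $g$ with
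\[
e=f(-x)f(x)+g(x)(\lambda^2-x^2).
\]
By Lemma \ref{lem:CO} and \eqref{box},
\[
u:=e^{-1}\left(f(-D)\delta_Z+g(D)\delta\right)\omega
\]
is a primitive of $\omega$. The coefficients of $f$ and $g$ are fixed polynomials in $\chi_V(Z)$ and $\chi_V(\Omega)$. Replacing these two scalars by $Z$ and $\Omega$, we see that the operator in parentheses is the action of an element of $\End(\wedge^\bullet\n^*)\otimes U(\g)$ that depends only on $Z$ and $\tau$. Its order is bounded in terms of $G$. This gives the estimate.
\end{proof}

\subsection{A single representation}
The first assertion of the next proposition is known \cite{BO2, HT}. What we need in addition is the bound on the number of derivatives. The proof constructs a homotopy to a residue of the resolvent, as Dang and Rivi\`ere \cite{DR} do for the ordinary de Rham complex.

\begin{prp}\label{prp:single}
The space $\rd C^{p-1}(V)$ is closed in $C^p(V)$, and $\oH^\bullet(V)$ is finite-dimensional. Put $m:=\lceil\Re\lambda+\rho\rceil+1$. Then $\omega$ has a primitive $u$ such that
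\[
\norm u_s\lesssim_V\norm\omega_{\max(s,m)+b_0}\qquad\text{for all }s\geq0.
\]
\end{prp}

\begin{proof}
The operator $R(z)$ is defined in all degrees outside a closed discrete set. Choose a positively oriented simple closed contour $\gamma$ in the half plane $\Re z>-\Re\lambda-1$ that avoids this set and encloses $\pm\lambda$. Define chain maps
\[
\Pi:=\frac1{2\pi\ri}\oint_\gamma R(z)\,dz,\qquad Q:=\frac1{2\pi\ri}\oint_\gamma\frac{R(z)}{z^2-\lambda^2}\,dz .
\]
On and inside $\gamma$, the arguments in \eqref{entries} have real part greater than $-m$. By Proposition \ref{prp:cont} (a),
\begin{equation}\label{PiQ}
\norm{\Pi\eta}_s+\norm{Q\eta}_s\lesssim_V\norm\eta_{\max(s,m)} .
\end{equation}
Write $\lambda^2-D^2=(\lambda^2-z^2)+(z+D)(z-D)$. Then \eqref{Rid} gives
\[
Q(\lambda^2-D^2)=-\Pi+\frac1{2\pi\ri}\oint_\gamma\frac{S(z-D)}{z^2-\lambda^2}\,dz=S-\Pi .
\]
With $h':=h+Q\delta$, we conclude from \eqref{box} and Lemma \ref{lem:S} that
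\begin{equation}\label{param}
1-\Pi=\rd h'+h'\rd .
\end{equation}

We claim that $\Pi$ has finite rank. Let $V_K$ be the space of $K$-finite vectors. It is finitely generated over $U(\n)$ by \cite{CO2}, so $\n^mV_K$ has finite codimension in $V_K$. For $v'\in\n^mV_K$, the identity \eqref{id1} shows that $r_\psi(z)v'$ is holomorphic for $\Re z>-m$. By Cauchy's theorem, each matrix entry of $\Pi$ vanishes on $V_\Sigma\cap\n^mV_K$, and hence has finite rank on $V_\Sigma\cap V_K$. The latter space is dense in $V_\Sigma$, and the entries are continuous by Proposition \ref{prp:cont} (a). This proves the claim.

By \eqref{param}, $\oH^\bullet(V)$ is finite-dimensional. Moreover, a cocycle $\eta\in C^p(V)$ is exact if and only if $\Pi\eta$ lies in the finite-dimensional space
\[
E:=\Pi C^p(V)\cap\rd C^{p-1}(V).
\]
This is a closed condition. Finally, choose a linear map $\sigma:E\to C^{p-1}(V)$ with $\rd\sigma=1$. Then $u:=h'\omega+\sigma\Pi\omega$ is a primitive of $\omega$, and the estimate follows from \eqref{PiQ}.
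\end{proof}

\section{Spectral decomposition and proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The spectral decomposition}
As $\Gamma$ is cocompact, there is a Hilbert space decomposition
\[
L^2(\Gamma\backslash G)=\widehat{\bigoplus_{i\in I}}\,V_i
\]
into irreducible representations. Let $\lambda_i$ be the exponent of $V_i$. An element $\omega\in\CA^p(\CF,\tau)$ is the same as a family of elements $\omega_i\in C^p(V_i)$ such that
\begin{equation}\label{parseval}
\norm\omega_s^2=\sum_{i\in I}\norm{\omega_i}_s^2<\infty\qquad\text{for all }s\geq0,
\end{equation}
and $\rd$ acts componentwise. Split $I$ into
\begin{align*}
I_1&:=\{i\in I\,:\,\lambda_i^2\leq-1\},\\
I_2&:=\{i\in I\setminus I_1\,:\,V_i\text{ is non-resonant}\},\\
I_3&:=I\setminus(I_1\cup I_2).
\end{align*}

\begin{lem}\label{lem:finite}
For every $L>0$, only finitely many $i\in I_3$ satisfy $\Re\lambda_i\leq L$.
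\end{lem}

\begin{proof}
For such $i$ we have $\abs{\lambda_i}\leq\max(1,L)$. Since \eqref{nonres} fails for every generator $Z\in\CZ_0$, the infinitesimal characters of these $V_i$ lie in a bounded set. The lowest $K$-types of an irreducible $(\g,K)$-module are bounded in terms of the norm of its infinitesimal character \cite[Chapters 5 and 6]{Vo}. Hence there are finitely many $K$-types such that each of these $V_i$ contains one of them.

On a $K$-isotypic component of $L^2(\Gamma\backslash G)$, the element $\Omega$ acts as a self-adjoint elliptic operator on a vector bundle over the compact manifold $\CX$. It has only finitely many eigenvalues in a bounded set, counted with multiplicity. The lemma follows.
\end{proof}

Put
\[
b:=\max\left(2\rho+2+b_0,\ b_1\right).
\]

\begin{prp}\label{prp:sum}
Let $1\leq p\leq n$ and $s\geq0$. Suppose that all components $\omega_i$ of $\omega\in\CA^p(\CF,\tau)$ are exact. Then $\omega$ has a primitive $u\in\CA^{p-1}(\CF,\tau)$ that satisfies \eqref{mainest}, with $C$ independent of $\omega$.
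\end{prp}

\begin{proof}
By Lemma \ref{lem:finite}, the set
\[
I_3(s):=\{i\in I_3\,:\,\Re\lambda_i<\kappa s+\rho+1\}
\]
is finite. Choose a primitive $u_i$ of $\omega_i$ by means of
\begin{itemize}
\item Proposition \ref{prp:imag}, if $i\in I_1$;
\item Proposition \ref{prp:nonres}, if $i\in I_2$;
\item Proposition \ref{prp:real}, if $i\in I_3\setminus I_3(s)$;
\item Proposition \ref{prp:single}, if $i\in I_3(s)$.
\end{itemize}
For every $s'\geq s$ we then have
\begin{equation}\label{almostall}
\norm{u_i}_{s'}\lesssim\norm{\omega_i}_{s'+b}\qquad\text{for all }i\in I\setminus I_3(s'),
\end{equation}
with a constant independent of $i$. Each $I_3(s')$ is finite and each $u_i$ is smooth. Hence $\sum_i\norm{u_i}_{s'}^2$ is finite for all $s'$. By \eqref{parseval}, the $u_i$ are the components of a smooth form $u$, and $\rd u=\omega$.

For $i\in I_3(s)$, the integer $m$ in Proposition \ref{prp:single} is at most $\kappa s+2\rho+2$. Thus
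\[
\norm{u_i}_s\lesssim_{V_i}\norm{\omega_i}_{\kappa s+b} .
\]
These finitely many estimates, together with \eqref{almostall} for $s'=s$, give \eqref{mainest}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:div}}
By Proposition \ref{prp:sum}, a form is exact if and only if all of its components are exact. By Proposition \ref{prp:single}, this is a closed condition. The estimate \eqref{mainest} is part of Proposition \ref{prp:sum}. This proves Theorem \ref{thm:main}.

The components of a closed form are closed, and their sum converges to it in the smooth topology. So we also obtain natural injections
\begin{equation}\label{sandwich}
\bigoplus_{i\in I}\oH^p(V_i)\hookrightarrow\oH^p(\CF,\tau)\hookrightarrow\prod_{i\in I}\oH^p(V_i)\qquad(0\leq p\leq n).
\end{equation}
They commute with $\CL$, and the first one has dense image.

The first assertion of Corollary \ref{cor:div} follows from the closedness of the range and the Hahn--Banach theorem. For the second, the Hahn--Banach theorem shows that $f$ lies in the closure of the smooth divergences in $W^{\kappa s+b}$. We can therefore write $f=\sum_{j\geq1}f_j$, where each $f_j$ is the divergence of a smooth vector field tangent to $\CF$ and
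\[
\sum_{j\geq1}\norm{f_j}_{\kappa s+b}\leq2\norm f_{\kappa s+b}.
\]
The primitives of the $f_j$ given by Theorem \ref{thm:main} form a series that converges in $W^s$. Its sum is the required solution.

\section{Hyperbolic manifolds and proof of Theorem \ref{thm:hyp}}\label{sec:hyp}

In this section $G=\SO_0(n+1,1)$ with $n\geq2$, and $\tau$ is trivial. Thus $\n$ is abelian, $M=\SO(n)$ and $\rho=n/2$. On functions on $\CX$ we have $\Omega=-\Delta$. Unless indicated otherwise, $\Ext$ groups are taken in the category of $(\g,K)$-modules.

\subsection{Spherical principal series}
Let $V$ be irreducible and unitary. For $z\in\C$, let $\oH^p(V)[z]$ be the $z$-eigenspace of $D$ in $\oH^p(V)$. Put
\[
\epsilon(V,z):=\begin{cases}\dim V^K,&\text{if }\chi_V(\Omega)=z^2-\rho^2;\\0,&\text{otherwise.}\end{cases}
\]
The following count is essentially contained in \cite{BO1, Ju}. We include a short proof.

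\begin{prp}\label{prp:count}
For $0\leq p\leq n$,
\[
\dim\oH^p(V)[z]=\begin{cases}
\dim\oH^p(\g,K;V_K\otimes F_k),&\text{if $z=\rho+k$ with $k\in\Z_{\geq0}$;}\\
\epsilon(V,z),&\text{if $z\notin\rho+\Z_{\geq0}$ and $p=n$;}\\
0,&\text{otherwise.}
\end{cases}
\]
\end{prp}

Let $I(z)$ be the $(\g,K)$-module of the normalized spherical principal series with parameter $z$. Thus $\Omega$ acts on it by $z^2-\rho^2$, its contragredient is $I(-z)$, and $I(-\rho)$ contains the constants. We use three known facts.
\begin{itemize}
\item The inclusion $V_K\subset V^\infty$ induces an isomorphism on $\n$-cohomology \cite{BO2, HT}.
\item Shapiro's lemma \cite[Chapter III, Section 2]{BW} gives
\[
\Ext^q(V_K,I(z))\cong\Ext^q_{(\m\oplus\fa\oplus\n,\,M)}(V_K,\C_{z+\rho}),
\]
where $H$ acts on $\C_{z+\rho}$ by $z+\rho$, and $M$ and $\n$ act trivially.
\item By \cite{Ko, JW}, $I(z)$ is generated by its $K$-fixed vector unless $z\in-\rho-\Z_{\geq0}$. For $k\geq0$ there are a module $U_k$ and exact sequences
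\begin{gather}
0\to F_k\to I(-\rho-k)\to U_k\to0,\label{seq1}\\
0\to U_k\to I(\rho+k)\to F_k\to0.\label{seq2}
\end{gather}
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prp:count}]
Put $h_q:=\dim\oH^{n-q}(V)[z]$, so that $h_{-1}=0$. By the first fact and Poincar\'e duality for $\n$, this is the dimension of the $(z+\rho)$-eigenspace of $H$ in $\oH_q(\n,V_K)^M$. Since $\dim\fa=1$, the Hochschild--Serre spectral sequence for the ideal $\n$ has only two columns. The second fact therefore gives
\begin{equation}\label{hq}
\dim\Ext^q(V_K,I(z))=h_q+h_{q-1}.
\end{equation}

(i) Assume that $z\notin\rho+\Z_{\geq0}$. The $(\g,K)$-module $\CQ:=U(\g)\otimes_{U(\fk)}\C$ is projective, and by the third fact it maps onto $I(-z)$. Its associated graded module is the polynomial ring in $n+1$ variables, on which $\Omega$ induces multiplication by the invariant quadratic form. Hence $\Omega-z^2+\rho^2$ is injective on $\CQ$, and its cokernel contains each space of spherical harmonics once and no other $K$-type. The same is true of $I(-z)$. So we have a projective resolution
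\[
0\to\CQ\xrightarrow{\ \Omega-z^2+\rho^2\ }\CQ\to I(-z)\to0 .
\]
It shows that $\Ext^q(V_K,I(z))\cong\Ext^q(I(-z),V_K^\vee)$ has dimension $\epsilon(V,z)$ for $q=0,1$, and vanishes for $q\geq2$. By \eqref{hq}, $h_0=\epsilon(V,z)$ and $h_q=0$ for $q\geq1$.

(ii) Assume that $z=\rho+k$ and that $V$ is not trivial. Put
\[
e_q:=\dim\Ext^q(V_K,F_k),
\]
so that $e_0=0$. If $V^K\neq\{0\}$, then $\chi_V(\Omega)<0$ by unitarity. Hence $\epsilon(V,-\rho-k)=0$, and by (i) all the groups $\Ext^q(V_K,I(-\rho-k))$ vanish. The sequence \eqref{seq1} then gives isomorphisms
\begin{equation}\label{iso}
\Ext^q(V_K,U_k)\cong\Ext^{q+1}(V_K,F_k).
\end{equation}
Consider the connecting map $\Ext^q(V_K,F_k)\to\Ext^{q+1}(V_K,U_k)$ of \eqref{seq2}. Its composition with \eqref{iso} is the Yoneda product with an element of
\[
\Ext^2(F_k,F_k)=\oH^2(\g,K;\End F_k)=\oH^2(\g,K;\C)=\oH^2(S^{n+1};\C)=\{0\}.
\]
So the connecting maps vanish, and \eqref{hq} becomes $h_q+h_{q-1}=e_{q+1}+e_q$. By induction, $h_q=e_{q+1}$. Since $F_k$ is self-dual, Poincar\'e duality \cite[Chapter I]{BW} gives
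\[
\dim\oH^p(V)[z]=e_{n+1-p}=\dim\oH^p(\g,K;V_K\otimes F_k).
\]

(iii) Assume that $z=\rho+k$ and that $V$ is trivial. Then $C^\bullet(V)=(\wedge^\bullet\n^*\otimes\C)^M$ consists of a line in degree $0$, where $D=\rho$, and a line in degree $n$, where $D=-\rho$. For $p\leq n$, the space $\oH^p(\g,K;F_k)$ is one-dimensional if $p=k=0$, and is zero otherwise. The two sides agree.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hyp}}
Put $z:=\beta+\rho$, so that $z^2-\rho^2=\beta(\beta+n)$. Then
\[
\sum_{i\in I}\epsilon(V_i,z)=\dim\ker\left(\Delta+\beta(\beta+n)\right).
\]
Matsushima's formula \cite[Chapter VII]{BW} reads
\[
\sum_{i\in I}\dim\oH^p(\g,K;(V_i)_K\otimes F_k)=\dim\oH^p(\Gamma,F_k).
\]
Both sums are finite. By Proposition \ref{prp:count}, only finitely many of the spaces $\oH^p(V_i)[z]$ are nonzero. By \eqref{sandwich}, their direct sum is the $\beta$-eigenspace of $\CL$ in $\oH^p(\CF)$. This gives the stated dimensions.

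Now let $p<n$. By \eqref{box}, $D^2$ acts on the finite-dimensional space $\oH^p(V_i)$ by a scalar. By Proposition \ref{prp:count}, zero is not an eigenvalue of $D$ there. Hence $D$ is diagonalizable on $\oH^p(V_i)$, and \eqref{sandwich} shows that the eigenspaces of $\CL$ span a dense subspace of $\oH^p(\CF)$. Since $\oH^p(\CF)$ is Hausdorff, it vanishes if and only if all these eigenspaces vanish. This completes the proof of Theorem \ref{thm:hyp}.

\end{document}
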